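# Level raising for GLₙ by a parity argument

Claude

*Autonomous unpublished manuscript*

**Abstract.** We reprove the level-raising theorem of Thorne and Karnataki using only algebraic modular forms on definite unitary groups. The geometric part of the known proof is replaced by the fact that a Gram determinant is a square. Several hypotheses, including all restrictions on the weight, turn out to be unnecessary.

## 1. Introduction

Let $E$ be a CM field with maximal totally real subfield $F$, and let $c\in G_F$ be a complex conjugation. Fix a prime $\ell$ and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$ by an isomorphism $\iota$. Let $\epsilon$ be the cyclotomic character. Frobenius elements are geometric.

A *parameter* of rank $n$ is a regular algebraic automorphic representation $\pi$ of $GL_n(\mathbb A_E)$ which is an isobaric sum of conjugate self-dual cuspidal representations. Write $r(\pi)$ for its Galois representation and $\bar r(\pi)$ for the semisimplified reduction.

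Fix a place $\nu=\omega\omega^c$ of $F$ split in $E$. Let $t_\omega$ generate the $\ell$-part of tame inertia at $\omega$.

**Theorem.** *Suppose $[F:\mathbb Q]$ is even. Let $\pi=\pi_1\boxplus\pi_2$ be a parameter of rank $n$ and weight $\lambda$, with $\pi_i$ cuspidal of rank $n_i$ and $n_1n_2$ even. Assume:*

1. *$\ell$ is banal, that is, $\ell\nmid q_\omega\prod_{i=1}^n(q_\omega^i-1)$.*
2. *$\pi_\omega$ has Iwahori-fixed vectors, and its Satake parameters reduce to $\bar\alpha q_\omega^{(n-1)/2},\dots,\bar\alpha q_\omega^{(1-n)/2}$ for some $\bar\alpha\in\overline{\mathbb F}_\ell^\times$.*
3. *$\bar r(\pi)(t_\omega)$ is unipotent with exactly two Jordan blocks.*

*Then there is a cuspidal parameter $\Pi$ of weight $\lambda$ such that $\bar r(\Pi)\cong\bar r(\pi)$ and $\Pi_\omega$ is an unramified twist of the Steinberg representation.*

*If the places of $F$ above $\ell$ split in $E$, and $\pi$ is unramified and $\iota$-ordinary there (the "ordinary case"), then $\Pi$ can be chosen $\iota$-ordinary.*

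This contains the main theorem of Karnataki [K], including the ordinary refinement in his §8. Condition 2 is his level-raising congruence, in which the printed factor $\bar\alpha$ should read $\bar\alpha^i$.

**Previous work.** Thorne [T2] proved the theorem under additional hypotheses, and Karnataki removed several restrictions on $E$ and $\omega$. Their proof uses:

- $p$-adic uniformization of unitary Shimura varieties and their integral models;
- degeneration of the weight spectral sequence;
- the Lan–Suh torsion-vanishing theorem [LS];
- Thorne's homological formalism for mod $\ell$ representations of $GL_n(E_\omega)$.

The variants suggested in [K] substitute other torsion-vanishing theorems. I know of no other proof. Among related results, Anastassiades and Thorne [AT] treat $n_1=n_2$ after a biquadratic extension. Yang [Y] proves cases of Ihara's lemma using torsion vanishing and the categorical local Langlands correspondence.

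**What is new.** The proof below uses none of the four ingredients listed. It also uses no Ihara lemma, deformation rings or automorphy lifting. It removes the following hypotheses of [K]:

- all conditions on the weight;
- the sign condition, and $n_1\ne n_2$;
- the restrictions on the ramification of $\pi$, of $\ell$ and of the prime below $\omega$.

The deep inputs are two characteristic-zero facts: the existence of $r(\pi)$, and Arthur's multiplicity formula. The earlier proofs also need the first. For descent and base change they need special cases of the second [La, CT], whereas we use it for general generic parameters. Our $\Pi$ may ramify at auxiliary places; the statement in [K] imposes no condition on the level.

**The idea.** If there are no new forms, the degeneracy map $d$ goes between self-dual modules of equal rank. So, in a one-parameter family, $\det(d^*d)$ has only zeros of even order.

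Twisting $\pi_1$ by characters gives a branch on which this determinant has a simple zero. Other branches could restore the parity. To cancel them, we compare spaces in which cuspidal parameters have equal multiplicities but $\pi$ does not (§6). This comparison needs some ramification at an inert place, which the same parity argument supplies (§5).

**Credits.** The Gram matrix is Ribet's [Ri]. Self-duality is used for level raising in [BG] and for patched modules in [Ma]. The auxiliary levels are those of [T1], and the use of ultrafilters follows [Sc]. The Hecke character in Lemma 4 is Liu's [Li]. Step 1 of §5 is the familiar pseudo-reflection argument (cf. [Ka, Ch. 1]).

## 2. Standard facts

**(G) Galois representations** [CH, Ca]. A parameter $\pi$ is tempered at every finite place, and $r(\pi)^c\cong r(\pi)^\vee\epsilon^{1-n}$. Local–global compatibility, including monodromy, holds away from $\ell$.

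**(L) Local packets** [Mo; CZ1, Thm 2.5.1]. At a nonsplit finite place, a tempered local parameter $\phi$ has a component group $\mathcal S_\phi$. This is the $\mathbb F_2$-space with one basis element for each distinct irreducible summand of $\phi$ that is conjugate self-dual of sign $(-1)^{n-1}$.

The members $\sigma$ of the packet of $\phi$, taken over both Hermitian spaces, correspond bijectively to the characters $\langle\cdot,\sigma\rangle$ of $\mathcal S_\phi$. The value on the image of $-1$ determines the space.

Packets are compatible with unitary parabolic induction. In particular, let $\phi=\phi_0\oplus\bigoplus_j(\xi_j\oplus\xi_j^{-1})$ with the $\xi_j$ unramified characters. The direct sum of its packet is
$$\bigoplus_\delta\ \xi_1\times\xi_2\times\cdots\rtimes\delta,$$
where $\delta$ runs over the packet of $\phi_0$. The character of each constituent extends that of $\delta$.

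**(M) Multiplicity formula** [Mo; KMSW; CZ2, Thms 2.1, 2.6]. Let $V$ be a totally positive definite Hermitian space. An automorphic representation of $U(V)$ has a base change $\boxplus\,\pi_i[b_i]$, with Galois representation $\bigoplus r_i\otimes(1\oplus\dots\oplus\epsilon^{1-b_i})$ (see also [La, Cor. 5.3]).

If all $b_i=1$, the base change is a parameter $\pi$. The representations with base change $\pi$ have multiplicity one, and are restricted tensor products $\otimes\sigma_v$ of members of the local packets.

- If $\pi$ is cuspidal, every such product occurs.
- If $\pi=\pi_1\boxplus\pi_2$, a product occurs exactly when $\prod_v\langle s_v,\sigma_v\rangle=1$. Here $s_v$ is the sum, with multiplicities, of the basis elements belonging to $\pi_{1,v}$.

The foundational results assumed in [Mo] are supplied by [AG+, HD].

**(D) Duality** [MVW, Ch. 4, §II]. Let $\theta$ be conjugation by a conjugate-linear isometry of a local Hermitian space. Then $\sigma\circ\theta\cong\sigma^\vee$ for every irreducible smooth $\sigma$. At a split place $\theta$ is transpose-inverse up to an inner automorphism, and this is the Gelfand–Kazhdan theorem.

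**(O) Ordinarity** [Ge, §2]. At split places above $\ell$, the spherical Hecke operators, normalized by the weight, preserve integral forms. Thus the Newton polygon of an unramified local component lies on or above its Hodge polygon. The component is ordinary exactly when the polygons agree, that is, when the normalized eigenvalues are units.

The Newton polygon of an isobaric sum merges those of its summands, and its Hodge polygon lies on or below their merged Hodge polygons. So the summands of an ordinary sum are ordinary, up to twist. Replacing them by ordinary summands of the same weights preserves the slopes, and hence ordinarity.

## 3. Families and the parity lemma

### Algebraic modular forms

Let $G=U(V)$ be definite of rank $m\le n$. Since $[F:\mathbb Q]$ is even, there is such a group that is quasi-split at all finite places.

Let $U=\prod U_v$ be Iwahori at $\nu$ and hyperspecial outside $S\cup\{\nu\}$. Here $S$ is a finite set containing the places above $\ell$ but not $\nu$. In the ordinary case take $U$ hyperspecial above $\ell$.

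Let $\mathcal O$ be the ring of integers of a sufficiently large $\ell$-adic field. Let $W$ be the algebraic representation of the relevant weight, with a $U_\ell$-stable lattice $W^\circ$. Consider the functions
$$a:G(\mathbb A_F^\infty)/U\to W,\qquad a(\gamma g)=\gamma a(g)\ \ (\gamma\in G(F)),\qquad g_\ell^{-1}a(g)\in W^\circ .$$
Let $M$ be their localization at the maximal ideal of the Hecke algebra defined by a given $\bar r$. In the ordinary case, keep only the ordinary part. In both applications we will check that only parameters occur as base changes.

For $g\in G_E$, let $\operatorname{Tr}(g)$ be the operator acting on the $\pi$-part by $\operatorname{tr}r(\pi)(g)$. By Chebotarev it is a limit of spherical Hecke operators at split places, so it is integral. Let $\mathcal H$ be the Hecke algebra of $(G(F_S),U_S)$ over $\overline{\mathbb Q}_\ell$, with the $\operatorname{Tr}(g)$ adjoined as central variables.

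### The pairing

Let $\theta_0$ be conjugation of matrix entries in an orthogonal basis of $V$. Choose $g_0\in G(\mathbb A_F^\infty)$ such that $\theta=\operatorname{Ad}(g_0^{-1})\theta_0$ preserves $U$. This is possible at hyperspecial and Iwahori places. At other places, replace $U_v$ by $U_v\cap\theta_0U_v$.

Since $W\circ\theta_0\cong W^\vee$, we obtain a bilinear pairing
$$\langle a,b\rangle=\sum_{g\in G(F)\backslash G(\mathbb A_F^\infty)/U}|\Gamma_g|^{-1}\bigl(a(g),\,b(\theta_0(g)g_0)\bigr),\qquad \Gamma_g=G(F)\cap gUg^{-1}.$$
Each $\Gamma_g$ is a finite subgroup of $GL_m(E_\omega)$, so its order is prime to $\ell$ by banality. The pairing is therefore perfect up to a power of $\ell$ depending only on the data at $\ell$.

The adjoint of translation by $g$ is translation by $\theta(g)^{-1}$. Write $h^*$ for the resulting adjoint of $h\in\mathcal H$. Spherical operators at split places are self-adjoint, so $\operatorname{Tr}(g)^*=\operatorname{Tr}(g)$. Applying (D) to composition factors gives:

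$$h\text{ and }h^*\text{ have the same characteristic polynomial on every finite-dimensional }\mathcal H\text{-module.}\tag{1}$$

### Auxiliary levels

Let $w$ be a split place outside $S\cup\{\nu\}$ with $q_w\equiv1\pmod{\ell^N}$. Choose a surjection $\log:k_w^\times\to\mathbb Z/\ell^N$, and put
$$\Lambda_N=\mathcal O[\mathbb Z/\ell^N]=\mathcal O[T]/\bigl((1+T)^{\ell^N}-1\bigr).$$
Let $P_0\subset GL_m(E_w)$ be the parahoric subgroup of type $(j,m-j)$. Let $P_1$ be the kernel of $\log\det$ on its first block.

The forms of level $P_1$ are free over $\Lambda_N=\mathcal O[P_0/P_1]$, because the $\Gamma_g$ have order prime to $\ell$. This remains true with an additional coefficient lattice at another place.

Now suppose that $\bar r(\mathrm{Frob}_w)$ has an eigenvalue $\beta$ of multiplicity exactly $j$. Consider the commuting operators
$$\mathsf U_i=[P_1\operatorname{diag}(\varpi 1_i,1_{m-i})P_1]\qquad(1\le i\le j).$$
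Let $M_N$ be the summand on which every $\mathsf U_i-\binom ji\beta^i$ is nilpotent modulo the maximal ideal of $\mathcal O$.

**Lemma 1** (cf. [T1, §5]). *Let $\zeta^{\ell^N}=1$. An automorphic representation $\sigma$ can contribute to the fibre of $M_N$ at $1+T=\zeta$ only if $\sigma_w=\sigma_1\times\sigma_2$, where:*

- *$\sigma_1$ carries the Frobenius eigenvalues reducing to $\beta$, and is an unramified representation twisted by a character extending $\zeta^{\log}$;*
- *$\sigma_2$ is unramified.*

*For such $\sigma$, the factor at $w$ is a line. In particular, the fibre at $T=0$ is isomorphic to $M\otimes\overline{\mathbb Q}_\ell$, compatibly with all Hecke operators away from $w$.*

*Proof.* The representation $\sigma_w$ is generic, so it is induced from segments. As $q_w\equiv1$, the Frobenius eigenvalues within a segment are congruent. Hence $\sigma_w=\sigma_1\times\sigma_2$, where $\sigma_1$ collects the segments reducing to $\beta$.

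Where $\mathsf U_j$ is invertible, the $P_1$-invariants are computed by the Jacquet module. There the $\mathsf U_i$ act, up to powers of $q_w$, by the elementary symmetric functions of the Frobenius eigenvalues of the first block. By the geometric lemma, the localization retains only $\sigma_1\boxtimes\sigma_2$. Taking invariants gives the claim. ∎

At $w$, take $\theta(g)=u\,{}^tg^{-1}u^{-1}$ with $u=\operatorname{diag}(1_j,\varpi1_{m-j})$. This preserves $P_1$, and makes the $\mathsf U_i$ and the elements of $P_0/P_1$ self-adjoint. Thus $\sum_{\delta\in P_0/P_1}\langle\delta a,b\rangle\delta^{-1}$ is a $\Lambda_N$-bilinear pairing on $M_N$, perfect up to a fixed power of $\ell$.

### Families

Fix a nonprincipal ultrafilter on $\mathbb N$. Since $\mathcal O[[T]]=\varprojlim\Lambda_N$ is compact, limits along the ultrafilter define a ring homomorphism $\prod_N\Lambda_N\to\mathcal O[[T]]$.

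Suppose we have free $\Lambda_N$-modules of a fixed rank, with $\mathcal H$-actions and pairings as above. Suppose that each $h\in\mathcal H$, the Gram matrices and their inverses have denominators bounded independently of $N$. Choose bases and take limits of matrices. The result is a free module over $\mathcal O[[T]]\otimes_{\mathcal O}\overline{\mathbb Q}_\ell$ with an $\mathcal H$-action and a perfect pairing. We call it a *family*.

Every sequence of operators with bounded denominators has a limit, and polynomial identities and traces pass to the limit. By Lemma 1, a choice of place $w=w_N$ for each $N$ gives a family $L=\lim M_N$.

Fix $T_0\in\overline{\mathbb Q}_\ell$ with $|T_0|<1$, an element $h\in\mathcal H$, and $\mu\in\overline{\mathbb Q}_\ell$. Put $A=\overline{\mathbb Q}_\ell[[T-T_0]]$. For a family $L$, let $L_\mu$ be the summand of $L\otimes A$ on which $h-\mu$ is nilpotent modulo $T-T_0$.

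**Lemma 2 (parity).** *Let $d:L\to L'$ and $d':L'\to L$ be $\mathcal H$-linear maps of families with $\langle da,b\rangle=\langle a,d'b\rangle$. Suppose that $L_\mu$ and $L'_\mu$ have equal rank and that $\det(d'd\mid L_\mu)\neq0$. Then this determinant has even order at $T_0$.*

*Proof.* Over $A$, let $C$ and $C'$ be the torsion submodules of the cokernels of $d$ and $d'$. Since $d'$ is the transpose of $d$, the module $C'$ is dual to $C$, with $h^*$ acting as the transpose of $h$. By (1), the generalized $\mu$-eigenspaces of $h$ on $C$ and $C'$ have equal dimension. The order of the determinant is the sum of these two dimensions. ∎

## 4. Local computations

### At $\omega$

Put $q=q_\omega$ and $[k]=(q^{k/2}-q^{-k/2})/(q^{1/2}-q^{-1/2})$. Let $\Phi$ be a Frobenius element at $\omega$, and set
$$x=1-\operatorname{Tr}(\Phi)\operatorname{Tr}(\Phi^{-1})/[n]^2 .$$
Let $K_0,K_1$ be the maximal compact subgroups of $GL_n(E_\omega)$ belonging to two consecutive lattices in the standard chain. Let $e_0,e_1,e_{01}$ be the idempotents of the *sign* characters of the finite Iwahori–Hecke algebras of $K_0$, $K_1$ and $K_0\cap K_1$.

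**Lemma 3.** *We have $e_0e_1e_0=(1-x)e_0$. On $\mathrm{St}_a(\alpha_1)\times\mathrm{St}_b(\alpha_2)$, the idempotents $e_0,e_1,e_{01}$ have ranks $1,1,2$, and*
$$x=\frac{[a][b]}{[n]^2}\bigl(q^{n/2}+q^{-n/2}-\alpha-\alpha^{-1}\bigr),\qquad\alpha=\alpha_1/\alpha_2.\tag{2}$$
*In particular, $x\ne0$ if this representation is tempered.*

*Proof.* First use trivial characters in place of sign characters. Then $e_0e_1e_0$ is the product of the averaged Hecke operators of $\operatorname{diag}(\varpi^{\pm1},1,\dots,1)$. Its Satake transform is $(\sum X_i)(\sum X_i^{-1})/[n]^2$. The Iwahori–Matsumoto involution fixes this central element and exchanges trivial and sign characters. This proves the identity.

The ranks are the numbers of double cosets of $S_a\times S_b$ in $S_n$ with respect to $S_n$ and $S_{n-1}$. Formula (2) follows because the Satake parameters sum to $\alpha_1[a]+\alpha_2[b]$. In the tempered case $\alpha$ has complex absolute value $1$, so $x\neq0$. ∎

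### At an inert place

Let $v\nmid2\ell$ be inert, and now put $q=q_v$. Call a tempered local parameter *almost unramified* if it is trivial on inertia and its monodromy operator has rank one.

In the quasi-split unitary group, let $K,K'$ be the two special maximal compact subgroups containing the standard Iwahori subgroup $I$, with $K$ hyperspecial. Let $e$ be the idempotent of $K$.

In rank $m=2k$, the finite Hecke algebra of $K'$ has generators $\mathsf T_1,\dots,\mathsf T_k$ with parameters $q^2,\dots,q^2,q$. Let $f$ be the idempotent of the character
$$\mathsf T_i\mapsto\kappa_i,\qquad \kappa_1=\dots=\kappa_{k-1}=q^2,\quad\kappa_k=-1.$$
In odd rank, let $f$ be the idempotent of $K'$. The Iwasawa decomposition and Frobenius reciprocity give the following rule.

> **(I)** The rank of $f$ on $\delta_1\times\delta_2\times\cdots\rtimes\delta$ is its rank on $\delta$, multiplied by the dimensions of the spherical subspaces of the $\delta_i$. The same holds for $e$.

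For $g\in G_F\smallsetminus G_E$, put
$$y(g)=\det\bigl(\epsilon(g)^m\,r(g^2)-1\bigr).$$
We regard this as a polynomial in the operators $\operatorname{Tr}(g^{2i})$. For $m$ even and Satake parameters $\alpha_j^{\pm1}$ at $v$, we have
$$y(\mathrm{Frob}_v)=\prod_{j=1}^k(q^{-1}\alpha_j-1)(q^{-1}\alpha_j^{-1}-1).$$

**Lemma 4.** *Let $m=2k$.*

*(a) $efe=C(q)^{-1}y(\mathrm{Frob}_v)\,e$, where $C(q)=\prod_{j=1}^k(1+q^{2j-3})(1+q^{1-2j})$.*

*(b) A tempered irreducible $\sigma$ with $f\sigma\ne0$ has an unramified or almost unramified parameter.*

*Proof.* (a) The function $efe$ is supported on $KK'K$, hence on Cartan double cosets with exponents in $\{0,1\}^k$. Its Satake transform therefore has degree at most one in each $\alpha_j+\alpha_j^{-1}$.

If $\alpha_j=q$, the spherical representation is a subquotient of $\xi_1\times\cdots\rtimes\mathbf 1_{U(2)}$, which $f$ kills by (I). So the transform is a constant multiple of $y$.

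To find the constant, use the character of the affine Hecke algebra extending $\kappa$ by $\mathsf T_0\mapsto q$. It sends $e$ and $f$ to $1$, and its Satake parameters are $\alpha_j=-q^{2j-2}$.

(b) Embed $\sigma$ in a representation induced from discrete series. By (I), the general linear factors are unramified characters. So it suffices to show that a discrete series $\delta$ of $U(2k)$, with $k\ge1$ and $f\delta\ne0$, is the Steinberg representation of $U(2)$.

For $P\in\mathbb C[X_1^{\pm1},\dots,X_k^{\pm1}]$, the Bernstein relations are
$$\mathsf T_iP=P^{s_i}\mathsf T_i+B_i(P-P^{s_i}),\qquad B_i=\frac{q^2-1}{1-X_{i+1}/X_i}\ \ (i<k),\qquad B_k=\frac{q-1}{1-X_k^{-1}}.$$
A nonzero vector in $f\delta$ identifies $\delta^I$ with $\mathbb C[X^{\pm1}]/J$ for an ideal $J$ satisfying
$$\kappa_iP^{s_i}+B_i(P-P^{s_i})\in J\qquad(P\in J).\tag{3}$$

Let $Z$ be the zero set of $J$. By (3), we can interchange the coordinates $\xi_i,\xi_{i+1}$ of a point of $Z$ and stay in $Z$, unless $\xi_i=q^2\xi_{i+1}$. So a coordinate of largest modulus can be moved to the first position. Casselman's criterion then shows that every coordinate of every point of $Z$ has modulus less than $1$.

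Hence $Z\cap s_kZ=\emptyset$, and some $P\in J$ has $P^{s_k}$ invertible modulo $J$. Multiplying (3) for $i=k$ by $1-X_k^{-1}$ gives $X_k-q^{-1}\in J$.

If $k\ge2$, apply (3) with $i=k-1$ and $P=X_k-q^{-1}$. It gives $X_{k-1}-q\in J$, which is impossible. So $k=1$, and $\delta$ is Steinberg. ∎

Now work in rank $n$. Let $V_v$ have quasi-split unitary group. Let $V'_v$ be the other Hermitian space if $n$ is even, and put $V'_v=V_v$ if $n$ is odd.

**Lemma 5.** *There is an idempotent $f'$ in the Hecke algebra of $U(V'_v)$ such that the total ranks on a tempered packet are:*

| local parameter | $e$ | $f$ | $f'$ |
|---|---|---|---|
| unramified | 1 | 1 | 0 |
| almost unramified | 0 | 1 | 1 |

*In the second row, the members detected by $f$ and $f'$ have opposite signs on the basis element of the two-dimensional summand.*

*Proof.* An almost unramified parameter has the form $\phi_0\oplus\bigoplus(\xi_j\oplus\xi_j^{-1})$. Here $\phi_0=\mathrm{Sp}_2$ for $n$ even, and $\phi_0=1\oplus\eta\,\mathrm{Sp}_2$ for $n$ odd, where $\eta$ is the unramified quadratic character.

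For $n$ even, the packet of $\phi_0$ consists of the Steinberg representation $\delta$ of the quasi-split $U(2)$ and the trivial representation $\delta'$ of the compact $U(2)$. Take $f'$ to be the idempotent of a special maximal compact subgroup.

For $n$ odd, the packet on $U(3)$ is $\{\delta,\delta'\}=\{\pi^2,\pi^s\}$ [Ro, §§12.2, 13.1]. The representation $\delta$ has a $K'$-fixed line and no $K$-fixed vector. The representation $\delta'$ is compactly induced from the cuspidal unipotent representation $\vartheta$ of $U_3(\mathbb F_q)$ [AL, §4].

On the vectors fixed by its pro-unipotent radical, $K$ acts on $\xi_1\times\cdots\rtimes\delta'$ by the Harish-Chandra induction of $1\boxtimes\vartheta$. Its endomorphism algebra is a finite Iwahori–Hecke algebra, so it has a constituent of multiplicity one. Take $f'$ to be a primitive idempotent for that constituent. It kills all subquotients of unramified principal series, by disjointness of Harish-Chandra series.

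The table now follows from (L) and (I). The characters of $\delta$ and $\delta'$ are distinct, and for $n$ odd they agree on the sum of the two basis elements. In both cases they therefore differ on the stated element. ∎

## 5. Adding ramification at an inert place

**Proposition 6.** *Let $\pi$ be a cuspidal parameter of even rank $m\le n$. Suppose that $\pi_\omega$ has Iwahori-fixed vectors and that $\bar r(\pi)(t_\omega)$ is a single unipotent Jordan block. Then there are an inert place $v$, outside any prescribed finite set, and a cuspidal parameter $\pi'$ such that:*

- *$\pi'$ has the same weight and residual representation as $\pi$, and has Iwahori-fixed vectors at $\omega$;*
- *$\pi'$ is almost unramified at $v$, and unramified at every other inert place where $\pi$ is unramified;*
- *in the ordinary case, $\pi'$ is unramified and ordinary above $\ell$.*

*Proof.* Take $G$ quasi-split at all finite places. Choose a level at which $\pi$ occurs, hyperspecial wherever $\pi$ and $E/F$ are unramified.

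A semisimple representation whose image contains a regular unipotent element is irreducible. Thus $\bar r=\bar r(\pi)$ is irreducible, even on $G_{E(\mu_{\ell^\infty})}$. In particular, only cuspidal parameters occur.

**Step 1. We may assume that the Zariski closure of the image of $r=r(\pi)$ contains $SL_m$.**

Use an auxiliary level $P_1$ with $j=N=1$, without localizing at the $\mathsf U_i$. The resulting module is nonzero and free over $\Lambda_1$, so its fibre at some $\zeta\ne1$ is nonzero. Replace $\pi$ by a parameter occurring there. The Zariski closure now contains $\operatorname{diag}(\zeta,1,\dots,1)$.

Its Lie algebra $\mathfrak g$ acts semisimply and contains the regular nilpotent $\log r(t_\omega)$, so it acts irreducibly. As $\ell$ is odd, the diagonal element grades it as $\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$. The outer pieces lie in the off-diagonal parts of the first column and the first row.

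If $b_1$ is the first basis vector, the span of $b_1$ and $\mathfrak g_{-1}b_1$ is $\mathfrak g$-stable. So $\mathfrak g_{-1}$ is the whole off-diagonal column. Dually, $\mathfrak g_1$ is the whole off-diagonal row. Together they generate $\mathfrak{sl}_m$.

**Step 2. A branch through $\pi$.**

Some element of $\bar r(G_{E(\mu_{\ell^\infty})})$ has two distinct eigenvalues. Otherwise the projective image would be an $\ell$-group and would fix a line. Chebotarev therefore supplies places $w_N$ as in Lemma 1, with a fixed multiplicity $0<j<m$.

Before choosing them, enlarge $S$, without changing $U$, so that it distinguishes the finitely many automorphic representations in $M$. By multiplicity one, some $h\in\mathcal H$ acts on $M\otimes\overline{\mathbb Q}_\ell$ as a projector onto a line in the $\pi$-part.

On $L=\lim M_N$, the operator $h$ thus has an analytic eigenvalue $\mu(T)$, with $\mu(0)=1$, which is simple throughout a small disc about $0$.

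Let $\mathcal G=G_E^{\mathbb N}$. For $g=(g_N)\in\mathcal G$, the operator $\lim\operatorname{Tr}(g_N)$ acts on this eigenline by an analytic function. This defines a pseudocharacter of $\mathcal G$ with values in the Henselian ring of convergent power series. At $T=0$ it is $\operatorname{tr}r(\lim g_N)$.

By the Nyssen–Rouquier theorem [BC, §1.4], it is the trace of a representation $\rho_T$ of $\mathcal G$ over that ring, with $\rho_0(g)=r(\lim g_N)$. Extend $\epsilon$ to $\mathcal G$ by limits as well.

**Step 3. Some $y(g)$ has a simple zero on this branch.**

Let $\mathcal N=\ker\rho_0\cap\ker\epsilon$. The derivative $\partial(\tau)=\frac{d}{dT}\rho_T(\tau)|_{T=0}$ is additive on $\mathcal N$ and equivariant for conjugation.

Let $\tau_0$ be a sequence of suitable generators of tame inertia at the $w_N$. Lemma 1 gives $\operatorname{tr}\rho_T(\tau_0^i)=m-j+j(1+T)^i$, and hence
$$\operatorname{tr}\partial(\tau_0)=\operatorname{tr}\partial(\tau_0)^2=j.$$
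So $\partial(\tau_0)$ is not scalar. By Step 1, the span of $\partial(\mathcal N)$ contains $\mathfrak{sl}_m$.

By (G) and Schur's lemma, $r(g^c)=\epsilon(g)^{1-m}r(g^{-1})^\dagger$, where $\dagger$ is the adjoint for a symmetric or alternating form. Differentiate the identity
$$\operatorname{tr}\rho_T(g^c)=\epsilon(g)^{1-m}\operatorname{tr}\rho_T(g^{-1})$$
for $g\tau$ and for $g$, and subtract. This gives $\partial(\tau^c)=-\partial(\tau)^\dagger$ for $\tau\in\mathcal N$.

The elements $\partial(\tau)+\partial(\tau^c)$ thus form an additive group spanning the Lie algebra of the form, and so are Zariski dense in it. As $m$ is even, we can choose $\tau$ such that $Y=\partial(\tau)+\partial(\tau^c)$ has distinct nonzero eigenvalues.

The $\mathbb Q_\ell$-Lie algebra of $(r\oplus\epsilon)(G_E)$ is reductive, and $\epsilon$ is nontrivial on its centre. Hence there is $z\in G_E$ with $r(z)$ scalar, $\epsilon(z)\in1+\ell\mathbb Z_\ell$, and $b=\log\epsilon(z)\ne0$.

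Put $g_a=c\tau z^a$ for a positive integer $a$. Then $g_a^2=\tau^c(z^c)^a\tau z^a$ and $r(z)r(z^c)=\epsilon(z)^{1-m}$. The matrices $\rho_T(z)/r(z)$ and $\rho_T(z^c)/r(z^c)$ are $1$ at $T=0$, so their $a$-th powers are analytic in $(a,T)$ near $(0,0)$. Therefore
$$\epsilon(g_a)^m\rho_T(g_a^2)=1+ab+TY+(\text{terms of degree}\ge2\text{ in }a,T).$$
Setting $T=aT'$ gives
$$a^{-m}y(g_a)=\det(b+T'Y)+O(a).$$
The polynomial $\det(b+T'Y)$ has $m$ simple roots. Fix $a$ sufficiently small $\ell$-adically. By Hensel's lemma, $y(g_a)$ has a simple zero $T_0$ in our disc.

**Step 4. Parity.**

Write $g_a=(g_N)$, with $g_N\in G_F\smallsetminus G_E$. By Chebotarev, choose inert places $v_N$, avoiding $S$, $2$ and the prescribed set, such that
$$\epsilon(\mathrm{Frob}_{v_N})\equiv\epsilon(g_N),\qquad y(\mathrm{Frob}_{v_N})\equiv y(g_N)\ \text{ on }M_N\pmod{\ell^N}.$$
Let $M'_N$ be $M_N$ with Iwahori level at $v_N$. At $v_N$, take $\theta$ to be conjugation in a Witt basis, so that $e$ and $f$ are self-adjoint.

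The numbers $q_{v_N}$ tend along the ultrafilter to $-\epsilon(z)^{-a}$, which is not a root of unity. On a set of $N$ in the ultrafilter, $e$ and $f$ therefore have bounded denominators. Also $C(q_{v_N})$ has a nonzero limit.

We have $eM'_N\cong M_N$. The module $fM'_N$ is free over $\Lambda_N$, since it consists of forms with coefficients in the lattice $f\cdot\mathcal O[K'/I]$.

Suppose that no parameter in any $M'_N$ is almost unramified at $v_N$. By Lemma 4(b), every parameter in $fM'_N$ is unramified there. By (M) and (I), $h$ has the same characteristic polynomial on $eM'_N$ and $fM'_N$.

So $L'=\lim fM'_N$ is a family. For $\mu=\mu(T_0)$, both $L_\mu$ and $L'_\mu$ have rank one. Take $d=f:L\to L'$ and $d'=e:L'\to L$. By Lemma 4(a), $d'd$ is a nonzero constant times $y(g_a)$. On $L_\mu$ this has a simple zero at $T_0$, contradicting Lemma 2. ∎

## 6. Proof of the theorem

Write $r(\pi)=r_1\oplus r_2$, $\bar r=\bar r(\pi)$ and $q=q_\omega$. By hypothesis 3, each $\bar r_i(t_\omega)$ is a single Jordan block. Hence $\bar r_i$ is irreducible and $\pi_{i,\omega}=\mathrm{St}_{n_i}(\alpha_i)$.

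**Step 1. Modify $\pi$.**

Order the factors so that $n_1$ is even. The new places below are chosen where the original $\pi$ is unramified.

If $n$ is even, apply Proposition 6 to $\pi_1$ and then to $\pi_2$. We may thus assume that $\pi_i$ is almost unramified at an inert place $v_i$ where the other factor is unramified. Put $\Sigma=\{v_1,v_2\}$.

If $n$ is odd, choose a unitary Hecke character $\psi$ of $E$ extending the quadratic character of $E/F$, unramified at $\omega$ and at the split places above $\ell$. Apply Proposition 6 to the parameter $\pi_1\otimes\psi$, at a place $v_1$ where $\psi$ is unramified, and untwist. Put $\Sigma=\{v_1\}$.

These changes preserve the weight, $\bar r$ and hypotheses 1–3. By (O) they also preserve ordinarity.

In an unramified local parameter of even dimension, both conjugate self-dual characters have even multiplicity. So $s_{v_1}$ is the basis element of the two-dimensional summand, and $s_{v_2}$, when present, is trivial.

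Hypothesis 2 gives $x(\pi)\equiv0$. By (2) and banality,
$$\alpha:=\alpha_1/\alpha_2\equiv q^{\pm n/2}.\tag{4}$$

**Step 2. There is $\gamma_0\in G_{E(\mu_{\ell^\infty})}$, of pro-order prime to $\ell$, acting on $\bar r_1$ and $\bar r_2$ by distinct scalars $\beta_1,\beta_2$.**

By Sylow's theorem, we may choose decomposition groups at $\omega$ and $\omega^c$ so that $\bar r(t_\omega)$ and $\bar r(t_{\omega^c})$ lie in a common $\ell$-group. This group fixes a complete flag in each $\bar r_i$.

A regular unipotent element fixes only one complete flag. So this flag is the monodromy flag at both places, and the Frobenius elements $\Phi$ at $\omega$ and $\Phi'$ at $\omega^c$ both preserve it.

Since $\pi_{i,\omega^c}=\mathrm{St}_{n_i}(\alpha_i^{-1})$, the element $\Phi\Phi'^{-1}$ acts on every graded piece of $\bar r_i$ by $\beta_i=\bar\alpha_i^2$. By (4) and banality, $\beta_1/\beta_2=q^{\pm n}\ne1$. Also $\epsilon(\Phi\Phi'^{-1})=1$. Take $\gamma_0$ to be the prime-to-$\ell$ part of $\Phi\Phi'^{-1}$.

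In particular, $\bar r_2$ is not a cyclotomic twist of $\bar r_1$. By (M), a base change with residual representation $\bar r$ is therefore either a cuspidal parameter, or a parameter $\pi'_1\boxplus\pi'_2$ whose summands lift $\bar r_1$ and $\bar r_2$.

**Step 3. Two spaces and two operators.**

Choose a definite $V$ of rank $n$ whose group is quasi-split at all finite places. Let $V'$ agree with $V$ outside $\Sigma$, and be as in Lemma 5 at $\Sigma$. It exists because either two discriminants change or none does.

Choose levels that agree outside $\Sigma$, with $\Sigma\subset S$. Make them small enough that $\pi$ has local packet members with fixed vectors, and that the idempotents of Lemma 5 lie in the Hecke algebras. Call the resulting modules $M(V)$ and $M(V')$.

A parameter that is Steinberg at $\omega$ is cuspidal. If one occurs in $M(V)$ or $M(V')$, it is the required $\Pi$. **Assume that none occurs.**

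Consider $\pi$ together with the finitely many noncuspidal parameters occurring in $M(V)$ or $M(V')$. Enlarge $S$, without changing the levels, so that $S\smallsetminus\Sigma$ distinguishes them. Choose a Hecke operator $h$ at $S\smallsetminus\Sigma$ which is a rank-one projector on the packet of $\pi$ and zero on the packets of the others.

We also need a polynomial $D$ in the operators $\operatorname{Tr}(g)$, with $D(\pi)=1$, such that:

> a parameter lifting $\bar r$ with $D\ne0$ is unramified or almost unramified at each $v\in\Sigma$.

Since $\bar r$ is unramified at $v$, inertia acts through its pro-$\ell$ quotient. The eigenvalues of a generator $t_v$ are roots of unity of bounded order. Take a polynomial in $\operatorname{Tr}(t_v)$ that vanishes at every possible value except $n$. Multiply it by the symmetric function
$$\sum_{i\ne j}\ \prod_{\substack{k\ne l\\ (k,l)\ne(i,j)}}(a_k-q_v^2a_l)$$
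of the eigenvalues $a_i$ of a Frobenius element of $E_v$.

If the monodromy has rank at least two, then at least two of these factors vanish, so the function is zero. For $\pi$, exactly one vanishes, by temperedness, so the function is nonzero. Take the product over $\Sigma$ and rescale to obtain $D$.

**Step 4. The twisting family.**

Let $\mathcal U$ be the group of $(S\cup\{\nu\})$-units of $E$. As $\ell$ is odd, $\mathcal U/\mathcal U^{\ell^N}$ injects into $E(\mu_{\ell^N})^\times$ modulo $\ell^N$-th powers. By Kummer theory, some pro-$\ell$ element $\gamma_1\in G_{E(\mu_{\ell^N})}$ induces the character $\operatorname{ord}_\omega:\mathcal U\to\mathbb Z/\ell^N\cong\mu_{\ell^N}$.

The product $\gamma_0\gamma_1$ induces the same character, and has the single eigenvalue $\beta_i$ on $\bar r_i$. Chebotarev now gives a split place $w_N$, with $q_{w_N}\equiv1\pmod{\ell^N}$, and a choice of $\log$, such that:

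- $\bar r_i(\mathrm{Frob}_{w_N})$ has the single eigenvalue $\beta_i$;
- $\log u\equiv-\operatorname{ord}_\omega u\pmod{\ell^N}$ for all $u\in\mathcal U$.

Use $w_N$, with $\beta=\beta_1$ and $j=n_1$, to form $M_N(V)$ and $M_N(V')$. Let $L(V)$ and $L(V')$ be their limits.

For $\zeta^{\ell^N}=1$, consider the open subgroup of $U(1)(\mathbb A_F)$ of elements integral at all finite places outside $S\cup\{\nu\}$. Define a character on it by $\zeta^{\operatorname{ord}_\omega}$ at $\nu$, by $\zeta^{\log}$ at $w_N$, and by $1$ elsewhere. By the second condition, it is trivial on rational points. So it extends to an automorphic character of $\ell$-power order. Let $\chi_\zeta$ be its base change to $E$.

By Lemma 1, the noncuspidal parameters in the fibre at $\zeta$ are exactly the $(\pi'_1\otimes\chi_\zeta)\boxplus\pi'_2$, with $\pi'_1\boxplus\pi'_2$ in the fibre at $1$. Indeed, the twist changes nothing at $S$ or at any nonsplit place, so it changes no sign in (M).

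On $(\pi_1\otimes\chi_\zeta)\boxplus\pi_2$, the operator $x$ acts by $x_\pi(\zeta-1)$, where
$$x_\pi(T)=\frac{[n_1][n_2]}{[n]^2}\Bigl(q^{n/2}+q^{-n/2}-\alpha(1+T)-\alpha^{-1}(1+T)^{-1}\Bigr).$$
By (4), $x_\pi$ has a zero $T_0$ with $|T_0|<1$. This zero is **simple**, because $q^n\ne1$.

**Step 5. Cancel the cuspidal parameters.**

Expand
$$\bigotimes_{v\in\Sigma}(f_v-e_v)-\bigotimes_{v\in\Sigma}f'_v=\sum_i\pm\,p_i$$
as a formal signed sum of idempotents, each on $U(V)$ or on $U(V')$. Let $L_i$ be the corresponding family $L(V)$ or $L(V')$, and put $h_i=Dhp_i$. We claim that for all $k\ge1$ and $l\ge0$,
$$\sum_i\pm\operatorname{tr}\bigl(h_i^kx^l\mid e_0L_i\bigr)=\pm\,x_\pi(T)^l,\tag{5}$$
where the sign on the right does not depend on $k$ or $l$. It suffices to check this on every fibre at every finite level $N$.

Consider a cuspidal parameter. If $D$ vanishes on it, it contributes zero. Otherwise, by (M), its contribution is a multiple of
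$$\prod_{v\in\Sigma}(\operatorname{rank}f_v-\operatorname{rank}e_v)-\prod_{v\in\Sigma}\operatorname{rank}f'_v.$$
This is zero by the table in Lemma 5.

Among noncuspidal parameters, $h$ kills all but the twist of $\pi$, and selects one line away from $\Sigma$. At $\Sigma$, only the terms $\otimes f_v$ and $\otimes f'_v$ survive, each with rank one. By Lemma 5 and Step 1, the two representations they select have opposite values of $\prod_v\langle s_v,\sigma_v\rangle$.

So exactly one of the two is automorphic. Which one does not depend on $N$ or $\zeta$. This proves (5).

Now work over an algebraic closure of $\operatorname{Frac}A$. The functions $(k,l)\mapsto\mu^k\xi^l$, for distinct pairs $(\mu,\xi)$ with $\mu\ne0$, are linearly independent. So (5) says that the joint eigenvalues $(\mu,\xi)$ of the pairs $(h_i,x)$ with $\mu\neq0$ cancel in the signed sum, except for one copy of $(1,x_\pi)$. Restricting to eigenvalues $\mu$ that reduce to $1$ at $T_0$, we obtain
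$$\sum_i\pm\operatorname{ord}_{T_0}\det\bigl(x\mid(e_0L_i)_1\bigr)=\pm\operatorname{ord}_{T_0}x_\pi=\pm1,\tag{6}$$
provided the determinants are nonzero. Here the subscript $1$ is taken with respect to $h_i$.

**Step 6. Each order in (6) is finite and even.**

Let $\pi'$ occur in $M(V)$ or $M(V')$. The number of Jordan blocks cannot decrease under reduction or semisimplification. So the unipotent matrix $r(\pi')(t_\omega)$ has at most two blocks. By our assumption it has exactly two. Thus $\pi'_\omega$ is a tempered product of two Steinberg representations.

Apply Lemma 3 to the fibre at $T=0$. It shows that $\det(x\mid e_0L_i)\ne0$, and that the source and target of
$$d:e_0L_i\oplus e_1L_i\longrightarrow e_{01}L_i,\qquad(a_0,a_1)\longmapsto a_0+a_1,$$
have equal rank.

At $\omega$, choose $\theta$ to reverse the standard lattice chain and interchange $K_0$ and $K_1$. Then $e_0^*=e_1$, $e_1^*=e_0$ and $e_{01}^*=e_{01}$. So the target is a family, and the source is a family for the pairing $\langle a_0,b_1\rangle+\langle a_1,b_0\rangle$.

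The adjoint of $d$ is $d'(b)=(e_0b,e_1b)$. Hence
$$d'd=\begin{pmatrix}1&e_0\\e_1&1\end{pmatrix},\qquad\det(d'd)=\det(1-e_0e_1e_0\mid e_0L_i)=\det(x\mid e_0L_i).$$
The same formula holds on the summands cut out by $h_i$. These summands have equal rank in source and target, since $d$ is generically an isomorphism.

By Lemma 2, every order on the left of (6) is even. Their signed sum is $\pm1$, a contradiction.

Therefore a parameter $\Pi$ that is an unramified twist of Steinberg at $\omega$ occurs in $M(V)$ or $M(V')$. It is cuspidal, has weight $\lambda$, and lifts $\bar r(\pi)$. In the ordinary case it is $\iota$-ordinary, because we kept only ordinary parts throughout. ∎

## References

- [AG+] H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. Mínguez, S. W. Shin, *Local intertwining relations and co-tempered A-packets of classical groups*, arXiv:2410.13504.
- [AL] J. Adler, J. Lansky, *Depth-zero base change for unramified U(2,1)*, J. Number Theory 114 (2005); arXiv:math/0601695.
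- [AT] C. Anastassiades, J. Thorne, *Raising the level of automorphic representations of GL₂ₙ of unitary type*, J. Inst. Math. Jussieu 21 (2022).
- [BC] J. Bellaïche, G. Chenevier, *Families of Galois representations and Selmer groups*, Astérisque 324 (2009).
- [BG] J. Bellaïche, P. Graftieaux, *Augmentation du niveau pour U(3)*, Amer. J. Math. 128 (2006).
- [Ca] A. Caraiani, *Local-global compatibility and the action of monodromy on nearby cycles*, Duke Math. J. 161 (2012).
- [CH] G. Chenevier, M. Harris, *Construction of automorphic Galois representations, II*, Cambridge J. Math. 1 (2013).
- [CT] L. Clozel, J. Thorne, *Level-raising and symmetric power functoriality, I*, Compos. Math. 150 (2014).
- [CZ1] R. Chen, J. Zou, *Local Langlands correspondence for unitary groups via theta lifts*, arXiv:2008.01771.
- [CZ2] R. Chen, J. Zou, *Arthur's multiplicity formula for even orthogonal and unitary groups*, arXiv:2103.07956.
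- [Ge] D. Geraghty, *Modularity lifting theorems for ordinary Galois representations*, Math. Ann. 373 (2019).
- [HD] C. Halleck-Dubé, *The weighted fundamental lemma for non-split groups*, arXiv:2611.26750.
- [K] A. Karnataki, *Level-raising for automorphic forms on GLₙ*, arXiv, 2021.
- [Ka] N. Katz, *Exponential sums and differential equations*, Ann. of Math. Studies 124 (1990).
- [KMSW] T. Kaletha, A. Mínguez, S. W. Shin, P.-J. White, *Endoscopic classification of representations: inner forms of unitary groups*, arXiv:1409.3731.
- [La] J.-P. Labesse, *Changement de base CM et séries discrètes*, in *On the stabilization of the trace formula*, International Press, 2011.
- [Li] Y. Liu, *Theta correspondence for almost unramified representations of unitary groups*, arXiv:2105.14223.
- [LS] K.-W. Lan, J. Suh, *Vanishing theorems for torsion automorphic sheaves on compact PEL-type Shimura varieties*, Duke Math. J. 161 (2012).
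- [Ma] J. Manning, *Patching and multiplicity 2ᵏ for Shimura curves*, Algebra Number Theory 15 (2021).
- [Mo] C. P. Mok, *Endoscopic classification of representations of quasi-split unitary groups*, Mem. Amer. Math. Soc. 235 (2015).
- [MVW] C. Mœglin, M.-F. Vignéras, J.-L. Waldspurger, *Correspondances de Howe sur un corps p-adique*, Lecture Notes in Math. 1291 (1987).
- [Ri] K. Ribet, *Congruence relations between modular forms*, Proc. ICM Warsaw 1983.
- [Ro] J. Rogawski, *Automorphic representations of unitary groups in three variables*, Ann. of Math. Studies 123 (1990).
- [Sc] P. Scholze, *On the p-adic cohomology of the Lubin–Tate tower*, Ann. Sci. Éc. Norm. Supér. 51 (2018).
- [T1] J. Thorne, *On the automorphy of l-adic Galois representations with small residual image*, J. Inst. Math. Jussieu 11 (2012).
- [T2] J. Thorne, *Raising the level for GLₙ*, Forum Math. Sigma 2 (2014), e16.
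- [Y] X. Yang, *On Ihara's lemma for definite unitary groups*, arXiv:2504.07504.
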